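\documentclass[11pt]{article}
\usepackage[body={16.7cm,23cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Hs}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\TT}{\widetilde T}
\newcommand{\bL}{\bar\Lambda}
\newcommand{\vac}{|0\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\begin{document}
\title{Correlation functions for the master solution of the\\
star-triangle relation and the deformed Virasoro algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We calculate all correlation functions of the square lattice model defined by
the Bazhanov--Sergeev master solution of the star-triangle relation.
Throughout both physical regimes the model is proved to have exactly one
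periodic Gibbs measure, with exponentially decaying correlations. The joint
distribution of the spins in any rectangle is an explicit infinite product times
a torus conformal block of the deformed Virasoro algebra, whose internal momenta
are the boundary spins. In particular, the distribution of a single spin is a
product of two theta functions. The corner transfer matrix and the vertex
operators are constructed in Hilbert space, and no analyticity assumptions are
made.
\end{abstract}

\section{Introduction}

For most solvable lattice models far less is known about correlations than about
the partition function. Baxter's corner transfer matrices \cite{Bax82} give
one-point functions. The vertex operator method gives multi-point functions of the
six-vertex, RSOS and eight-vertex models \cite{JM,LP,LaP}. These derivations
rely on assumptions about the infinite lattice; see \cite{FK} for recent proofs
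of several of Baxter's formulae. Among Ising-type models, order parameters were
derived for the Kashiwara--Miwa \cite{JMO} and chiral Potts \cite{Bax05} models.
Bazhanov and Sergeev \cite{BS} discovered that both descend from one
\emph{master model} with continuous spins and positive weights, whose
star-triangle relation is Spiridonov's elliptic beta integral \cite{Sp}. They
obtained its partition function by the inversion relation method. We know of no
exact calculation, even a heuristic one, of any of its correlation functions.
Here we find all of them, with a complete proof.

Let $\mathsf p,\mathsf q$ be the nomes of \cite{BS}, and put $q_1=\mathsf p^2$,
$q_2=\mathsf q^2$, $\rho=\mathsf{pq}=e^{-\eta}\in(0,1)$. The two physical regimes are
\begin{equation}\label{reg}
\text{(i)}\quad 0<q_1,q_2<1,\qquad\qquad\text{(ii)}\quad q_2=\bar q_1 .
\end{equation}
In both of them $m_n=(1-q_1^n)(1-q_2^n)$ is positive. Define
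\[
\{z\}=\prod_{j,k\ge0}(1-zq_1^jq_2^k),\qquad
K(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n\,m_n(1+\rho^{2n})}\Big),
\]
so that $K(z)K(\rho^2z)=\{z\}$. The edge weight of \cite{BS}, including its
normalization factor $\kappa(\alpha)$, is
\begin{equation}\label{W}
\W_\alpha(x,y)=\frac{N_\alpha(x,y)}{N_{-\alpha}(x,y)},\qquad
N_\gamma(x,y)=\frac{K(\rho^2e^{2\gamma})}{\prod_{\pm,\pm}\{\rho\, e^{\gamma\pm ix\pm iy}\}} .
\end{equation}
It is continuous and positive for $|\alpha|<\eta$. All weights are even in each
spin, so we take $x\in[0,\pi]$. Every integral over a spin below is with respect to
the single-spin measure
\begin{equation}\label{mu}
\mu(dx)=\frac{e^{\eta/4}}{2\pi}\,\vartheta_1(x,\mathsf p)\,\vartheta_1(x,\mathsf q)\,dx,
\qquad |\mu|=\sum_{n\ge0}\rho^{n(n+1)}=\prod_{j\ge1}\frac{1-\rho^{4j}}{1-\rho^{4j-2}} .
\end{equation}
The total mass $|\mu|$ follows from the Fourier series of $\vartheta_1$ and Gauss's identity.

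Fix $0<\alpha<\eta$. We draw the square lattice diagonally, with the spins at the
midpoints of the sides of the unit squares (\emph{cells}) of $\mathbb Z^2$. A cell
with spins $x,y,x',y'$ on its right, bottom, left and top sides contains four
edges and has the weight
\begin{equation}\label{cell}
\mathsf c(x,y;x',y')=\W_\alpha(x,y)\,\W_{\eta-\alpha}(y,x')\,\W_\alpha(x',y')\,\W_{\eta-\alpha}(y',x).
\end{equation}

The answer involves the Fock space $\F$ of the oscillators
\[
[b_n,b_{-k}]=n\beta_n\delta_{nk},\qquad b_n^*=b_{-n},\qquad
\beta_n=\frac{m_n}{1+\rho^{2n}}\qquad(n,k\ge1),
\]
with vacuum $\vac$ and level operator $L$, where $[L,b_{-n}]=nb_{-n}$. Let
\[
\Lambda(z)=\exp\Big(\sum_{n\ge1}\frac{b_{-n}}nz^n\Big)\exp\Big(-\sum_{n\ge1}\frac{b_n}nz^{-n}\Big),
\]
and let $\bL(z)$ be the same expression with $b$ replaced by $-b$. Then
\begin{equation}\label{T}
T^x(z)=e^{ix}\Lambda(\rho z)+e^{-ix}\bL(z/\rho)
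\end{equation}
is the current of the deformed Virasoro algebra \cite{SKAO}. Its primary
operator $V=V_\gamma(x,y)$ is defined by $\langle0|V\vac=1$ and
\begin{equation}\label{V}
z\,g(e^\gamma/z)\,g(e^{-\gamma}/z)\,T^x(z)\,V=g(e^\gamma z)\,g(e^{-\gamma}z)\,V\,T^y(z),
\qquad g(z)=\frac{(-\rho z;\rho^4)_\infty}{(-\rho^3z;\rho^4)_\infty}.
\end{equation}
We shall see that \eqref{V} gives each matrix element of $V$ in finitely many steps,
and that $V$ is a bounded operator for $|\gamma|<\eta$. Put
$\Xi=\prod_{j\ge1}(1-\rho^{4j-2})^{-1}$.

\begin{theorem}
In both regimes \eqref{reg} and for all $0<\alpha<\eta$, the model has exactly one
periodic Gibbs measure. Its connected correlations decay exponentially.

Let $Q$ be a rectangle of cells, with boundary spins $x_1,\dots,x_n$ listed clockwise
and $x_{n+1}=x_1$. If $x_j,x_{j+1}$ lie on the same side of $Q$, put $\gamma_j=0$.
Otherwise let $\gamma_j\in\{\alpha,\eta-\alpha\}$ be the parameter of the edge joining
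them. The joint density of all spins of $Q$ with respect to $\mu$ is
\begin{equation}\label{main}
\frac1\Xi\,\prod_{\text{cells of }Q}\mathsf c\ \cdot\
\prod_{j=1}^n\frac{N_{-\gamma_j}(x_j,x_{j+1})}{N_{-\eta}(x_j,x_j)}\ \cdot\
\Tr_\F\prod_{j=1}^n\Big(e^{-\gamma_jL}\,V_{\gamma_j}(x_j,x_{j+1})\,e^{-\gamma_jL}\Big),
\end{equation}
where the operators are ordered from left to right and their product is of trace class.
\end{theorem}

Here ``periodic'' means invariant under a finite-index subgroup of translations. By
compactness, \eqref{main} is therefore the limit of the correlation functions on
large tori. It is also the limit of their spatial averages in large squares with
arbitrary boundary conditions.

Two marginals are especially simple. A single spin has the law $\mu/|\mu|$, that is,
\begin{equation}\label{one}
\operatorname{Prob}(x\in dx)=\frac{\vartheta_1(x,\mathsf p)\,\vartheta_1(x,\mathsf q)}{\pi\,\vartheta_2(0,\mathsf{pq})}\,dx .
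\end{equation}
Thus the effect of the rest of the lattice on one spin cancels exactly, at every
temperature. The two spins at the ends of an edge $\W_\alpha$ have the density, with
respect to $\mu\otimes\mu$,
\begin{equation}\label{two}
\frac{N_\alpha(x,y)\,N_{-\alpha}(x,y)}{\Xi\,N_{-\eta}(x,x)\,N_{-\eta}(y,y)}\,
\Tr_\F\big(\rho^{2L}V_\alpha(x,y)\,\rho^{2L}V_\alpha(y,x)\big).
\end{equation}
The expansion of this trace in levels converges geometrically. With
$k=\cosh\alpha/\cosh\eta$ it begins
\[
1+\frac{\rho^2}{\beta_1}\Big(\frac{(\cos y-k\cos x)^2}{\cosh^2\eta-\cos^2x}
+\frac{(\cos x-k\cos y)^2}{\cosh^2\eta-\cos^2y}\Big)+\cdots .
\]

The lattice emerges from the algebra in the following way. The relations of the
algebra survive when the current is multiplied by a certain elliptic function
$\lambda(z)$, which exchanges integer and half-integer modes. One multiplication turns
all the representations \eqref{T} into the same irreducible representation $\K$, so
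that $x$ is forgotten. A second one turns $\K$ into the direct integral of the
representations \eqref{T} with the measure $\mu$. Hence $\K\cong L^2(\mu)\otimes\K$,
as befits a half-infinite row of spins. The grading of $\K$ generates the corner
transfer matrix, and \eqref{W} appears as the exchange coefficient of the
intertwiners. To show that the resulting traces describe the Gibbs measure, we prove
that a bounded number of particles cannot affect a long spatial average.

Several ingredients come from earlier work. The scheme of traces of vertex operators
is that of \cite{JM}, and the deformed Virasoro algebra underlies its RSOS version
\cite{LP}, at other values of $q_1,q_2$. The half-integer algebra was introduced by
Shiraishi \cite{Sh}; see also \cite{BG}. The link with Zamolodchikov--Faddeev
algebras is due to Lukyanov \cite{Lu}. The left and right fields in Section~5 follow
Lechner \cite{Le}, and multiplication of a field by an inner function is in the
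spirit of Longo and Witten \cite{LW}. Up to a free boson factor, $V$ is the operator
whose matrix elements are Nekrasov factors \cite{Ne,FOS}. In that language the
trace in \eqref{main} is the instanton sum of a five-dimensional circular $SU(2)$
quiver, and \eqref{R2} below has the form of the duality wall equation proposed by
Gaiotto and Kim \cite{GK}. This analogy guided us, but the proofs do not use it.

Section~2 collects properties of the free field. The corner transfer matrix is
constructed in Section~3 and the vertex operators in Section~4. The Theorem is proved
in Section~5. One matrix element is evaluated in the Appendix.

\section{The deformed Virasoro algebra}
\subsection{The free field}

Modes are defined by $\Lambda(z)=\sum\Lambda_nz^{-n}$, and likewise for other fields, so
$\Lambda_n^*=\bL_{-n}$. For $\phi=\sum\phi_nz^n$ we write $\Lambda(\phi)=\sum\phi_n\Lambda_n$.
A vector in a graded space is \emph{finite} if it has finitely many graded components. Put
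\[
f(z)=\sum_{l\ge0} f_lz^l=\exp\sum_{n\ge1}\frac{\beta_nz^n}n,\qquad
\hat f(z)=(1-z)f(z)=\prod_{i=1,2}\frac{(q_iz;\rho^4)_\infty}{(q_i\rho^2z;\rho^4)_\infty}.
\]
The function $\hat f$ is analytic for $|z|\le\rho^{-2}$, has no zeros for $|z|\le1$,
and $\hat f(1)>0$. Normal ordering gives the factor $f(w/z)^{-1}$ for
$\Lambda(z)\Lambda(w)$ and $\bL(z)\bL(w)$, and the factor $f(w/z)$ for
$\Lambda(z)\bL(w)$ and $\bL(z)\Lambda(w)$.

\begin{lemma}\label{L1}
(a) $\sup_n\|\Lambda_n\|<\infty$.

(b) Suppose that $\psi$ is finite and $\Lambda_n\psi=\epsilon_n\bL_n\psi$ for all $n\ge1$,
where $|\epsilon_n|\le\rho^2$. Then $\psi\in\mathbb C\vac$.
\end{lemma}

\begin{proof}
For finite $\psi$, let $\sum X_ku^k$ be the constant term in $z$ of
$\langle\psi,{:}\Lambda(z)\bL(uz){:}\psi\rangle$. It is a Laurent polynomial. Its value
and derivative at $u=1$ give $\sum X_k=\|\psi\|^2$ and $\sum kX_k=0$. Also
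\begin{equation}\label{X}
\|\Lambda_n\psi\|^2=\sum_lf_lX_{n+l},\qquad \|\bL_n\psi\|^2=\sum_lf_lX_{-n-l},
\end{equation}
and these are bounded in $n$ for fixed $\psi$.

(a) Write $1/\hat f=\sum u_mz^m$. By \eqref{X}, for every $n$,
\[
\sum_{m\ge0}u_m\big(\|\Lambda_{n+m}\psi\|^2+\|\bL_{1-n+m}\psi\|^2\big)=\|\psi\|^2 .
\]
Multiply by $e^{-\epsilon|n-n_0|}$ and sum over $n$. The $u_m$ decay exponentially and
have sum $1/\hat f(1)$. So for a small fixed $\epsilon$ all squared norms on the left
get positive coefficients, and that of $\|\Lambda_{n_0}\psi\|^2$ is at least $1/(2\hat f(1))$.

(b) Since $2-\beta_n=(1+q_1^n)(1+q_2^n)/(1+\rho^{2n})>0$, all coefficients of
$z(1-z)^{-2}f(z)^{-1}=\sum_{n\ge1}w_nz^n$ are positive. By \eqref{X},
\[
\sum_{n\ge1}w_n\|\Lambda_n\psi\|^2=\sum_{k>0}kX_k=\sum_{k>0}kX_{-k}=\sum_{n\ge1}w_n\|\bL_n\psi\|^2 .
\]
The hypothesis forces both sides to vanish. Then $\Lambda(z)\psi$ has no negative powers
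of $z$. The same is true of $\exp(-\sum b_nz^{-n}/n)\psi$, so $b_n\psi=0$ for all $n\ge1$.
\end{proof}

Normal ordering also gives
\begin{gather*}
z\hat f(w/z)\Lambda(z)\Lambda(w)=-w\hat f(z/w)\Lambda(w)\Lambda(z),\\
\hat f(w/z)^{-1}\Lambda(z)\bL(w)+(z/w)\hat f(z/w)^{-1}\bL(w)\Lambda(z)=\delta(w/z),
\end{gather*}
where $\delta(u)=\sum_{n\in\mathbb Z}u^n$. By Lemma~\ref{L1}(a) these may be multiplied by
functions analytic on $|z|=|w|=1$. With $\sigma(u)=-\hat f(u)/(u\hat f(1/u))$ we obtain
\begin{equation}\label{ZF}
\Lambda(z)\Lambda(w)=\sigma(z/w)\Lambda(w)\Lambda(z),\qquad
\Lambda(z)\bL(w)=\sigma(w/z)\bL(w)\Lambda(z)+\hat f(1)\delta(w/z).
\end{equation}

\subsection{The reflection operator}

Write $\omega=e^{ix}$. The modes $T_n^x=\omega\rho^{-n}\Lambda_n+\omega^{-1}\rho^n\bL_n$
satisfy $T_n^*=T_{-n}$ and, on finite vectors \cite{SKAO},
\begin{equation}\label{DVA}
\sum_{l\ge0}f_l\,(T_{n-l}T_{m+l}-T_{m-l}T_{n+l})=\frac{m_1}{1-\rho^2}(\rho^{-2n}-\rho^{2n})\,\delta_{n+m,0}.
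\end{equation}
For $n>m$ this replaces $T_nT_m$ by a scalar and by products with a lower intermediate
level. By induction, every word in the $T_n$ applied to $\vac$ is a universal linear
combination of words with non-decreasing indices. In particular, vacuum expectations
of words depend on $x$ only through $\cos x$.

\begin{lemma}\label{L2}
Words in $T^x_{-n}$, $n\ge1$, applied to $\vac$ span the finite vectors. So do words in
$\bL_{-n}$, $n\ge1$. There is a level-preserving unitary $R(\omega^2)$ with $R\vac=\vac$
and $RT^x_n=T^{-x}_nR$. On each level it extends analytically to $|\omega^2|\le1$, with
norm at most one.
\end{lemma}

\begin{proof}
The operators $\omega T^x_{-n}=\rho^{-n}(\bL_{-n}+\omega^2\rho^{2n}\Lambda_{-n})$ and
$\omega T^{-x}_{-n}$ are polynomials in $\omega^2$. For $|\omega|\le1$, a vector of positive
level orthogonal to the ranges of all $\omega T^x_{-n}$ vanishes by Lemma~\ref{L1}(b).
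This proves the spanning statements, the second being the case $\omega=0$.

For $|\omega|=1$, words in $\omega T^x_{-n}$ and the same words in $\omega T^{-x}_{-n}$
have equal Gram matrices. This defines $R$. It is rational on each level, and it has
no pole in the closed disc because the former words span there. The maximum principle
bounds its norm.
\end{proof}

\section{The corner transfer matrix}
\subsection{The twisted current}

A \emph{test function} is a series $F=\sum F_rz^r$, with all $r$ in $\mathbb Z$ or all in
$\mathbb Z+\frac12$, which converges near the annulus $\rho\le|z|\le\rho^{-1}$.
Since $g(z/\rho)g(\rho z)=1+z$, we can define
\[
\chi(z)=z^{1/2}\,\frac{g(1/z)}{g(z)},\qquad
\lambda(z)=\chi(\rho z)=\rho^{1/2}\,\frac{z^{1/2}+z^{-1/2}}{g(\rho z)\,g(\rho/z)} .
\]
Then $\lambda$ is a test function, $\lambda(z/\rho)=\chi(z)=\lambda(\rho z)^{-1}$, and $|\chi|=1$
on the unit circle $\mathbb T$. By the maximum principle $|\lambda|<1$ inside the annulus.

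For $r\in\mathbb Z+\frac12$ put
\begin{equation}\label{tw}
\TT_r=\rho^{-r}\Lambda_{r+1/2}+\rho^r\bL_{r-1/2},\qquad \TT_r^*=\TT_{-r}.
\end{equation}
For test functions of the appropriate type, $T^x(F)=\sum F_nT^x_n$ and
$\TT(F)=\sum F_r\TT_r$ converge in norm.

The $\TT_r$ obey \eqref{DVA} on finite vectors, by the same normal ordering as for
\eqref{T}. Indeed, $\Lambda(z)$ and $\bL(z)$ have only been multiplied by $z^{1/2}$ and
$z^{-1/2}$. Now write $f_l=\hat f(1)+f'_l$, so that $\sum|f'_l|\rho^{-2l}<\infty$. The part
of \eqref{DVA} with $\hat f(1)$ telescopes to a finite sum, and the rest converges in norm.
In this form the relation holds on all of $\F$. Hence \eqref{DVA} holds on every vector
annihilated by all $\TT_r$ with large $r$.

The unitary operator $E=\exp\sum_{n\ge1}(-\rho)^n(b_{-n}-b_n)/(nm_n)$ satisfies
$E\Lambda(z)E^{-1}=\Lambda(z)\,g(z)/g(1/z)$. Put $d=2L$ and $C_\omega=\omega^dE$. From
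$T^x(F)=\omega\Lambda(F(z/\rho))+\omega^{-1}\bL(F(\rho z))$ we get
\begin{equation}\label{C}
C_\omega\,T^x(\lambda z^r)\,C_\omega^{-1}=\omega^{-2r}\,\TT_r .
\end{equation}

\subsection{The hidden grading}

The operators \eqref{tw} are not homogeneous with respect to $L$, but they are
homogeneous for another grading.

\begin{lemma}\label{L3}
The $\TT_r$ act irreducibly on $\F$. There is a self-adjoint operator $D$ with spectrum
in $\mathbb Z_{\ge0}$ such that $s^D\TT_rs^{-D}=s^{-2r}\TT_r$ for $|s|=1$. Its kernel is
spanned by a unit vector $\Omega$ with $\langle0|\Omega\rangle\ne0$, and
$\Tr\rho^{2D}\le\Xi$. For $s=\omega^{-2}$ the operator $s^D$ is proportional to
\begin{equation}\label{G}
G_s=C_{1/\omega}R(\omega^2)C_\omega^{-1}=s^LE\,R(1/s)\,E^{-1}s^L .
\end{equation}
\end{lemma}

\begin{proof}
Consider the equations $\TT_r\psi=t\,\delta_{r,1/2}\,\psi$ for $r>0$. For the level
components $\psi_k$ they read
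\[
\rho^{1/2-n}\Lambda_n\psi_k=(t\delta_{n1}-\rho^{n-1/2}\bL_{n-1})\psi_{k-1},\qquad n\ge1 .
\]
By Lemma~\ref{L1}(b), any solution has $\psi_k=\langle0|\psi\rangle\,\pi_k(t)$ for certain
fixed vector-valued polynomials $\pi_k$, with $\pi_0=\vac$. The vacuum itself is a
solution with $t=\rho^{1/2}$.

Words in $\TT_{-r}$, $r>0$, applied to $\vac$ span the finite vectors, because their top
components are words in $\bL_{-n}$. A bounded operator commuting with all $\TT_r$
preserves $\mathbb C\vac$ by the uniqueness just shown, and so is a scalar. This proves
irreducibility.

By \eqref{C}, $G_s\TT_rG_s^{-1}=s^{-2r}\TT_r$. Thus $G_s\vac$ is a solution with
$t=\rho^{1/2}s$, and its components are $Z(s)\pi_k(\rho^{1/2}s)$, where
$Z(s)=\langle0|ER(1/s)E^{-1}\vac$. By Lemma~\ref{L2}, $Z$ is analytic in $1/s$ in the disc
and continuous up to $\mathbb T$, with $Z(1)=1$. Hence $Z\ne0$ almost everywhere on $\mathbb T$, and
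$\overline{Z(s)}=\sum_{j\ge j_0}z_js^j$ there, with $z_{j_0}\ne0$. The unit vectors
\[
\psi(s)=s^{-j_0}\,\overline{Z(s)}\,Z(s)^{-1}\,G_s\vac
\]
have no negative Fourier modes in $s$. Their mean over $\mathbb T$ has vacuum component
$z_{j_0}\ne0$. It is annihilated by all $\TT_r$ with $r>0$, because $s\psi(s)$ has mean
zero. Normalize this mean and call it $\Omega$.

By uniqueness at $t=0$, $\Omega$ is an eigenvector of $G_s$. Divide $G_s$ by the eigenvalue.
By irreducibility the result is a strongly continuous representation $s^D$ of $\mathbb T$.
Let $\Pi_j$ be its spectral projections. The vector $\Omega=\Pi_0\Omega$ is an average of
multiples of $s^D\vac$, so it is proportional to $\Pi_0\vac$. The relation
$\TT_{1/2}\Pi_j\vac=\rho^{1/2}\Pi_{j-1}\vac$ now gives $\Pi_j\vac=0$ for all $j<0$.
The $\TT_{-r}$ raise $D$ and generate $\F$ from $\vac$. Therefore $D\ge0$.

Finally, $\Omega$ is cyclic by irreducibility, and the ordering argument of Section~2.2
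applies to it. So the multiplicity of $j$ is at most the number of partitions of $j$
into odd parts.
\end{proof}

We write $\K$ for the space $\F$ equipped with the current $\TT$ and the grading $D$.
The operator $e^{-\gamma D}$ will be the corner transfer matrix. By \eqref{C}, the
unitary $B_x=e^{i\theta(x)}\omega^{-D}C_\omega$ from $\F$ to $\K$ satisfies
\begin{equation}\label{B}
B_x\,T^x(\lambda F)=\TT(F)\,B_x .
\end{equation}
The following lemma, proved in the Appendix, is where the weights of the master model appear.

\begin{lemma}\label{L4}
There is a continuous choice of the phase $\theta(x)$ such that, for $|s|\le1$ and $e^\gamma=\rho s$,
\begin{equation}\label{Mehler}
\langle0|B_x^*\,s^D\,B_y\vac=n(x)\,n(y)\,N_\gamma(x,y),\qquad n(x)=N_{-\eta}(x,x)^{-1/2}.
\end{equation}
\end{lemma}

\section{Vertex operators}
\subsection{The exchange relation}

Define, at first only as matrices between finite vectors,
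\[
\Phi^x(u)=e^{uD}B_xe^{-ud},\qquad \Phi_x(u)=e^{(u-\eta)d}B_x^*e^{(\eta-u)D}.
\]
For real $u$ we have $\Phi_x(u)=\Phi^x(\eta-u)^*$. Replace $F$ by $z^{1/2}g(\rho/z)F$ in
\eqref{B}, conjugate by the gradings, and take adjoints. This shows that both operators obey
\begin{equation}\label{Ward}
z^{1/2}g(\zeta^2/z)\,T(z)\,\Phi(u)=\zeta\,g(z/\zeta^2)\,\Phi(u)\,T(z),\qquad \zeta=\rho^{1/2}e^u,
\end{equation}
where $T$ stands for $T^x$ on $\F$ and for $\TT$ on $\K$.

The matrix elements of $\Phi_x(\frac{\eta-\gamma}2)\Phi^y(\frac{\eta+\gamma}2)$ are formal
Laurent series in $e^{\gamma/2}$. Using \eqref{Ward} twice, we see that this product
satisfies \eqref{V}. In modes, \eqref{V} reads
\[
\sum_{k\ge0}c_k\,T^x_{n+1-k}V=\sum_{k\ge0}c_k\,VT^y_{n+k},\qquad
\sum_k c_kz^k=g(e^\gamma z)g(e^{-\gamma}z),\quad c_0=1 .
\]
Let $m\ge1$ and let $\xi,\xi'$ be homogeneous. The case $n=m-1$ expresses
$\langle T^x_{-m}\xi,V\xi'\rangle$ through finitely many matrix elements of lower total level.
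The case $n=-m$ does the same for $\langle\xi,VT^y_{-m}\xi'\rangle$. By Lemma~\ref{L2}, a
solution is thus determined by its vacuum element.

It follows that $V_\gamma(x,y)$ exists, is unique, and is even in $\gamma$. Its entries are
Laurent polynomials in $e^\gamma$, continuous in $x,y$. By Lemma~\ref{L4},
\begin{equation}\label{PhiV}
\Phi_x\big(\tfrac{\eta-\gamma}2\big)\,\Phi^y\big(\tfrac{\eta+\gamma}2\big)
=n(x)\,n(y)\,N_\gamma(x,y)\,V_\gamma(x,y).
\end{equation}
In particular the series converge absolutely for $\gamma<\eta$, uniformly in $x,y$.
Setting $x=y$ shows that, for finite $\xi$ and $u<\eta$, the vector $\Phi^x(u)\xi$ belongs
to $\K$ and is continuous in $(x,u)$. Comparing \eqref{PhiV} at $\gamma$ and $-\gamma$ gives
\begin{equation}\label{exch}
\Phi_x(u)\,\Phi^y(v)=\W_{v-u}(x,y)\,\Phi_x(v)\,\Phi^y(u),\qquad |u-v|<\eta .
\end{equation}

\subsection{Completeness}

For a continuous function $\varphi(x)$ with values in finitely many levels of $\F$, put
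$J(u)\varphi=\int\Phi^x(u)\varphi(x)\,\mu(dx)$.

\begin{lemma}\label{L5}
(a) $J=J(\eta)$ extends to a unitary operator $L^2(\mu)\otimes\F\to\K$, and $\Tr\rho^{2D}=\Xi$.

(b) For $0<u<\eta$ the operators $\Phi^x(u)$ and $\Phi_x(u)$ are bounded uniformly in $x$, and
\begin{align}
\big(J^*\Phi^y(u)\xi\big)(x)&=\W_u(x,y)\,\Phi_x(u)B_y\,\xi,\label{R1}\\
B_y\Phi_y(u)\,\psi&=\int\W_{\eta-u}(x,y)\,\Phi^x(u)\,(J^*\psi)(x)\,\mu(dx).\label{R2}
\end{align}
\end{lemma}

\begin{proof}
(a) Put $t=e^{-\epsilon}$ and $e(z)=(q_1z;q_1)_\infty(q_2z;q_2)_\infty$, so that
$\{z\}=(1-z)e(z)\{\rho^2z\}$. Then
\[
\W_{\eta-\epsilon}(x,y)=\frac{1-t^2}{\prod_{\pm,\pm}(1-te^{\pm ix\pm iy})}\;r_t(x,y),\qquad
r_1(x,x)^{-1}=e(1)\,e(e^{2ix})\,e(e^{-2ix}),
\]
with $r_t$ jointly continuous up to $t=1$. The first factor is the Poisson kernel of the
Chebyshev polynomials of the second kind. It is an approximate identity for
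$\frac2\pi\sin^2y\,dy$. The product formula for $\vartheta_1$ gives
$r_1(y,y)\mu(dy)=\frac2\pi\sin^2y\,dy$, so $\W_{\eta-\epsilon}$ is an approximate identity
for $\mu$. By \eqref{exch}, as $\epsilon\downarrow0$,
\[
\|J(\eta-\epsilon)\varphi\|^2=\iint\W_{\eta-2\epsilon}(x,y)\,
\langle\Phi^x(\epsilon)\varphi(x),\Phi^y(\epsilon)\varphi(y)\rangle\ \longrightarrow\ \|\varphi\|^2 .
\]
The same limit holds with $e^{-\epsilon d}\varphi$ in place of $\varphi$ on the left. Since
$J(\eta-\epsilon)e^{-\epsilon d}=e^{-\epsilon D}J$, monotone convergence shows that $J$ is an isometry.

Next, $\rho^DJ\varphi=\int B_x\rho^d\varphi(x)$. Computing the Hilbert--Schmidt norm and
using \eqref{mu} and Lemma~\ref{L3}, we find
\[
\Tr(\rho^DJJ^*\rho^D)=|\mu|\,\Tr\rho^{2d}=\Xi\ \ge\ \Tr\rho^{2D}.
\]
Since $JJ^*$ is a projection, it must be the identity.

(b) On $\operatorname{Re}u=\eta$ the norm of $J(u)$ is $1$, and on $\operatorname{Re}u=0$ it is at
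most $|\mu|^{1/2}$. By the three lines theorem $J(u)$ is bounded in between. Integrating
\eqref{exch} gives, for finite $\xi$,
\[
\langle J\varphi,\Phi^y(u)\xi\rangle=\big\langle J(\eta-u)\big(\W_u(\cdot,y)\varphi\big),\,B_y\xi\big\rangle .
\]
As $J$ is onto, this proves the bound and \eqref{R1}. Relation \eqref{R2} follows from the
adjoint of \eqref{R1} at $\eta-u$, applied to $J^*\psi$.
\end{proof}

By \eqref{PhiV}, $V_\gamma$ is therefore bounded for $|\gamma|<\eta$.

\section{Correlation functions}
\subsection{The transfer matrix}

Define a unitary $A:\K\to L^2(\mu)\otimes\K$ by $(A\psi)(y)=A_y\psi=B_y(J^*\psi)(y)$.
Formulae containing $A_y$ hold for almost every $y$. Put $M_x(u)=\Phi^x(u)\Phi_x(u)$ and
$M_x=M_x(\alpha)$. The definitions give, for $0<u<\eta$,
\begin{equation}\label{AM}
M_x(u)^*=M_x(\eta-u),\qquad A_xe^{-uD}=e^{-uD}M_x(u),\qquad A_x\rho^D=B_x\rho^dB_x^* .
\end{equation}
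Apply to $A_yM_x$ the relation \eqref{R1}, then \eqref{R2} twice, and then \eqref{R1} again.
This gives the first of the identities
\begin{equation}\label{rec}
A_yM_x=\int_{x',y'}\mathsf c(x,y;x',y')\,M_{x'}A_{y'},\qquad
M_{x'}A_y^*=\int_{x,y'}\mathsf c(x,y;x',y')\,A_{y'}^*M_x .
\end{equation}
The second is the adjoint of the first at $\eta-\alpha$. From \eqref{B} and \eqref{Ward},
\begin{equation}\label{int}
A_y\TT(\lambda^2F)=\TT(F)A_y,\qquad M_x\TT(g_1F)=\TT(g_2F)M_x,
\end{equation}
where $g_1=\zeta^2g(z/\zeta^2)^2$, $g_2=z\,g(\zeta^2/z)^2$ and $\zeta^2=\rho e^{2\alpha}$.
Both $g_1$ and $g_2$ are test functions. The first has no zero on $|z|=\rho$, and the
second has none on $|z|=1/\rho$.

Let $\Hs$ be the space of Hilbert--Schmidt operators on $\K$, with scalar product
$\Xi^{-1}\Tr Y^*Y'$. It contains the unit vector $\Upsilon=\rho^D$. Define a bounded operator
$\mathbf T$ and a unitary $U$ on $\Hs$ by
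\[
\mathbf TY=\int_x M_xYM_x,\qquad A_yY=(UY)A_y^* .
\]
Both fix $\Upsilon$. For $U$ this holds because $A_y\rho^D$ is self-adjoint. For $\mathbf T$ it follows from
\begin{equation}\label{contr}
\Phi_x(\alpha)\rho^D\Phi^x(\alpha)=\rho^d,\qquad \int_x\Phi^x(\alpha)\rho^d\Phi_x(\alpha)=\rho^D,
\end{equation}
which restate $B_x^*B_x=1$ and $JJ^*=1$.

Let $Q$ be a rectangle with $w$ columns and $h$ rows, and let $O$ be a bounded function of
its spins. Denote the right and left boundary spins, numbered upwards, by $\bx,\bx'$. Denote
the bottom and top spins, numbered from the left, by $\by,\by'$. Let $t[O](\bx,\by;\bx',\by')$
be the integral of $O\prod\mathsf c$ over the interior spins. With
$A_\by=A_{y_1}\cdots A_{y_w}$, define a bounded operator $X[O]$ on $\Hs$ by
\begin{equation}\label{XO}
A_\by\,(X[O]Y)=\int_{\bx,\bx',\by'}t[O](\bx,\by;\bx',\by')\;
M_{x'_1}\cdots M_{x'_h}\,A_{\by'}Y\,M_{x_h}\cdots M_{x_1}.
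\end{equation}
Stacking rectangles corresponds to multiplying these operators. By the first identity
in \eqref{rec}, $X[1]=\mathbf T^h$, and adding a column on the left of $Q$ does not change
$X[O]$. By the second, adding a column on the right replaces $X[O]$ by $U^{-1}X[O]U$.

We will prove that every periodic Gibbs measure $\nu$ satisfies
\begin{equation}\label{goal}
\nu(O)=\langle\Upsilon,X[O]\Upsilon\rangle .
\end{equation}

\subsection{Particles}

We recall the Fock representation of \eqref{ZF}; see \cite{Le}. The maps
$\Psi\mapsto\sigma(z_{i+1}/z_i)\Psi(\dots,z_{i+1},z_i,\dots)$ generate a unitary action of
the symmetric group on $L^2(\mathbb T^k)$. Let $P_k$ project onto the invariant subspace
$\mathcal P_k$. For $\Psi\in\mathcal P_{k-1}$ set
\[
a^*(\phi)\Psi=\sqrt k\,P_k(\phi\otimes\Psi),\qquad a'^*(\phi)\Psi=\sqrt k\,P_k(\Psi\otimes\phi),
\]
and put $a(\phi)=a^*(\bar\phi)^*$, $a'(\phi)=a'^*(\bar\phi)^*$. Then $\hat f(1)^{1/2}a$ and
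$\hat f(1)^{1/2}a^*$ satisfy \eqref{ZF} in place of $\Lambda$ and $\bL$.

Let $\mathsf L(F)$ and $\mathsf R(F)$ be left and right multiplication by
$\hat f(1)^{-1/2}\TT(F)$ on $\Hs$.

\begin{lemma}\label{L6}
There is a unitary identification $\Hs=\bigoplus_k\mathcal P_k$, with $\Upsilon$ as the vacuum,
such that on each $\mathcal P_k$
\begin{align}
\mathsf L(F)&=a^*\big(z^{-1/2}F(\rho z)\big)+a\big(z^{1/2}F(z/\rho)\big),\label{Lf}\\
\mathsf R(F)&=a'^*\big(z^{-1/2}F(z/\rho)\big)+a'\big(z^{1/2}F(\rho z)\big).\label{Rf}
\end{align}
The operators $U$ and $\mathbf T$ act on $\mathcal P_k$ as multiplication by $\prod_i\chi(z_i)^2$
and $\prod_i\tau(z_i)$, where $\tau(z)=\lambda(e^{\eta-2\alpha}z)^2$ and $\max_{\mathbb T}|\tau|<1$.
\end{lemma}

\begin{proof}
By \eqref{int}, $U\mathsf L(\lambda^2F)=\mathsf L(F)U$. Since $U\Upsilon=\Upsilon$, the moment
$\Xi^{-1}\Tr\big(\rho^{2D}\TT(F_1)\cdots\TT(F_p)\big)$ is unchanged when all $F_i$ are
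multiplied by $\lambda^{2j}$. This multiplication replaces $\Lambda_n$ in \eqref{tw} by
\[
\Lambda^{(j)}_n=\Lambda(\chi^{2j}z^n)=E^{-2j}\Lambda_{n+j}E^{2j},
\]
and $\bL_{-n}$ by its adjoint. These operators satisfy \eqref{ZF} and are uniformly bounded.

They also tend strongly to zero as $j\to\infty$. Indeed, on a finite vector only the Laurent
coefficients of $\chi^{2j}$ below a fixed index contribute. The sum of their moduli is
exponentially small, since $|\chi|<1$ on $|z|=\rho$.

Now move all $\Lambda^{(j)}$ to the right by \eqref{ZF}. The coefficients are absolutely
summable and independent of $j$. Every non-constant monomial tends weakly to zero. So the
moment equals the constant term, which is the corresponding vacuum expectation in the
Fock representation. The vacuum is cyclic for the operators on the right of \eqref{Lf}.
The vector $\Upsilon$ is cyclic for the $\mathsf L(F)$, by irreducibility. This gives the
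identification and \eqref{Lf}.

Since $\rho^D\TT_r=\rho^{-2r}\TT_r\rho^D$, the operator $\mathsf R(z^r)$ appends the letter
$\rho^{-2r}\mathsf L(z^r)$ at the right end of any word applied to $\Upsilon$. So it changes the
parity of $k$, raises $k$ by at most one, and has the raising part stated in \eqref{Rf}.
The rest of \eqref{Rf} follows from $\mathsf R(z^r)^*=\mathsf R(z^{-r})$.

By \eqref{int}, $\mathbf T\mathsf L(g_1F)=\mathsf L(g_2F)\mathbf T$. Since $g_1(\rho z)\ne0$ on
$\mathbb T$, words of length at most $k$ in the $\mathsf L(g_1F)$ applied to $\Upsilon$ span a
dense subspace of $\bigoplus_{l\le k}\mathcal P_l$. Hence $\mathbf T$ preserves this sum.
So does $\mathbf T^*$, which is $\mathbf T$ at $\eta-\alpha$. Thus $\mathbf T$ preserves
$\mathcal P_k$, and the top components give the multiplier $g_2(\rho z)/g_1(\rho z)=\tau(z)$.
The argument for the unitary $U$ is the same.
\end{proof}

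\subsection{Spatial averages}

\begin{lemma}\label{L7}
Let $X=X[O]$ and suppose that $\langle\Upsilon,X\Upsilon\rangle=0$. Then for every $p\ge1$,
\[
\Big\|\,\mathbf T\,\Big(\frac1n\sum_{j=0}^{n-1}U^{-pj}XU^{pj}\Big)\,\mathbf T\,\Big\|\longrightarrow0
\qquad(n\to\infty).
\]
\end{lemma}

\begin{proof}
The norm of $\mathbf T$ on $\mathcal P_k$ tends to zero with $k$. It therefore suffices to treat
each block $X_{lk}=P_lXP_k$, viewed as a map $L^2(\mathbb T^k)\to L^2(\mathbb T^l)$.

Let $\mathcal I$ be the closed span of the operators $\mathsf K_iY$ and $Y\mathsf K_i$, where $Y$ is
bounded and $\mathsf K_i$ is a compact operator acting in the $i$-th variable only. The averages
of any element of $\mathcal I$ tend to zero in norm. To see this we may take $\mathsf K$ to be the
projection onto a unit vector $\phi$. By Cauchy--Schwarz, the average then has norm at most
$\|Y\|\,\|\frac1n\sum_j\chi^{-2pj}\mathsf K\chi^{2pj}\|^{1/2}$. The last average tends to zero
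even in Hilbert--Schmidt norm, because $\langle\phi,\chi^{2j}\phi\rangle\to0$ for the
non-constant analytic phase $\chi^2$.

The class $\mathcal I$ is stable under tensoring with bounded operators. It is also stable under
multiplication on either side by permutations and by continuous functions, since these
can be approximated by sums of products. Let $\Pi^-$ project $L^2(\mathbb T)$ onto the span of
$z^j$ with $j<0$, and put $\Pi^+=1-\Pi^-$. Their commutators with continuous functions are compact.

We prove $X_{lk}\in\mathcal I$ by induction on $k$. We have $X_{00}=0$, and any other block with
$kl=0$ has rank at most one. Let $k,l\ge1$. By \eqref{int} and \eqref{XO},
\begin{equation}\label{Xint}
X\,\mathsf L(\lambda^{2w}g_1^hF)=\mathsf L(\lambda^{2w}g_2^hF)\,X,\qquad
X\,\mathsf R(g_2^hF)=\mathsf R(g_1^hF)\,X .
\end{equation}
In the first relation take $F=(z/\rho)^{j+1/2}$ with $j<0$. The annihilation parts in
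\eqref{Lf} are then $O(\rho^{2|j|})$. With $\phi_i(z)=(\lambda^{2w}g_i^h)(\rho z)$ this gives
\[
\sqrt k\,X_{lk}(\phi_1z^j\otimes\Psi)=\sqrt l\,P_l(\phi_2z^j\otimes X_{l-1,k-1}\Psi)+O(\rho^{2|j|})\|\Psi\| .
\]
The errors are summable over $j$, so
\[
\sqrt k\,X_{lk}(\phi_1\Pi^-\otimes1)-\sqrt l\,P_l(\phi_2\Pi^-\otimes X_{l-1,k-1})\in\mathcal I .
\]
The second term is in $\mathcal I$ by induction, and $\phi_1$ has no zero on $\mathbb T$. Hence
$X_{lk}\Pi^-_1\in\mathcal I$, where the subscript indicates the variable.

In the same way, the second relation in \eqref{Xint} with $F=(\rho z)^{j+1/2}$, $j\ge0$, gives
$X_{lk}\Pi_k^+\in\mathcal I$. Let $\pi$ represent a permutation taking the first variable to the
last, in the action of Section~5.2. Then $X_{lk}\pi=X_{lk}$, and $\pi\Pi_1^+-\Pi_k^+\pi$ is a
limit of sums of operators $Y\mathsf K_1$. Therefore $X_{lk}\Pi_1^+\in\mathcal I$ as well, and so
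$X_{lk}\in\mathcal I$.
\end{proof}

\subsection{The Gibbs measure}

We now prove \eqref{goal}. Let $\nu$ be invariant under $p\mathbb Z^2$, and put
$c=\langle\Upsilon,X[O]\Upsilon\rangle$. Let $O_n$ be the average of the horizontal translates of
$O-c$ by $0,p,\dots,(n-1)p$. Enclose them in a rectangle $Q_n$ with a margin of at least one
cell on every side. Choose its height $h$ divisible by $p$ and independent of $n$.
For this rectangle $\|X[1]\|=1$, and $\|X[O_n]\|\to0$ by Lemma~\ref{L7}.
Below, constants $C$ do not depend on $n$, while $C_n$ may.

For fixed side spins $\bx,\bx'$, regard $t[\,\cdot\,]$ as the kernel of an operator
$t_n[\,\cdot\,](\bx,\bx')$ on the $L^2$ space of the horizontal boundary spins. We claim that
\begin{equation}\label{claim}
a_n:=\sup_{\bx,\bx'}\|t_n[1](\bx,\bx')\|\le C,\qquad
\sup_{\bx,\bx'}\|t_n[O_n](\bx,\bx')\|\le\delta_n,\qquad 0<\delta_n\to0 .
\end{equation}
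By \eqref{AM}, the functions
\[
\theta_\psi(\bx)=\langle\Omega,M_{x_1}\cdots M_{x_h}\psi\rangle
=\langle\Omega,A_{x_1}\cdots A_{x_h}e^{-\alpha D}\psi\rangle,\qquad\psi\in\K,
\]
are dense in $L^2(\mu^{\otimes h})$, because $A$ is unitary and $e^{-\alpha D}$ has dense range.
The map $Y\mapsto A_\by Y$ identifies $\Hs$ with $L^2\otimes\Hs$. In the second factor take the
matrix element of \eqref{XO} from $|\psi\rangle\langle\Omega|$ to $|\Omega\rangle\langle\psi'|$. This yields
\begin{equation}\label{test}
\Big\|\int_{\bx,\bx'}t_n[\,\cdot\,](\bx,\bx')\,\theta_\psi(\bx')\,\theta_{\psi'}(x_h,\dots,x_1)\Big\|
\le\|X[\,\cdot\,]\|\,\|\psi\|\,\|\psi'\| .
\end{equation}
The side spins enter only through $4h$ positive continuous edge weights. Hence
$a_n\le C\|\int_{\bx,\bx'}t_n[1]\|$. Choose $\theta_\psi\theta_{\psi'}$ so close to $1$ in $L^1$
that \eqref{test} gives $a_n\le C+a_n/2$. This proves the first bound.

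By positivity of the weights, the functions $t_n[O_n](\bx,\bx')$ are then uniformly bounded and
equicontinuous in operator norm. By \eqref{test} and density, their integrals against any product
of an integrable function of $\bx$ and one of $\bx'$ tend to zero. So they tend to zero uniformly.
This proves \eqref{claim}. As the weights are real, \eqref{claim} also holds for the real and
imaginary parts of $O_n$. Let $O_n'$ be either part.

Stack $m$ copies of $Q_n$, and add one row of cells at the top and one at the bottom.
Let $Z_b(s)$ be the partition function of the stack with fixed boundary spins $b$, with the factor
$1+sO'_n$ inserted in each copy. By \eqref{claim},
\[
|Z_b(s)|\le C_n(C+|s|\delta_n)^m .
\]
On the other hand, \eqref{XO} gives $1=\|\mathbf T^{mh+2}\|\le C_nC^m\sup_bZ_b(0)$. A change of $b$
alters $Z_b(0)$ by a factor of at most $C_nC^m$. Hence $Z_b(0)\ge C_n^{-1}C^{-m}$ for all $b$.

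Let $P_m(s)$ be the $\nu$-expectation of the product of the $m$ inserted factors. Since $\nu$ is a
Gibbs measure, $P_m(s)$ is an average of $Z_b(s)/Z_b(0)$. With $\kappa=\sup|O-c|$, this polynomial satisfies
\[
|P_m(s)|\le C_nC^m\quad\text{for }|s|\le1/\delta_n,\qquad
|P_m(s)|\le e^{m\kappa|s|}\quad\text{for all }s .
\]
Fix a real $s\neq0$ with $\kappa|s|\le\frac12$, and let $0<\epsilon<|s|$. Jensen's inequality and
Hadamard's three circles theorem give, for large $n$,
\[
s\,\nu(O_n')-\kappa^2s^2\ \le\ \limsup_{m\to\infty}\frac{\log P_m(s)}m\ \le\
\kappa\epsilon+C\,\frac{\log(|s|/\epsilon)}{\log(1/(\epsilon\delta_n))} .
\]
Here $\nu(O_n')$ is the real or imaginary part of $\nu(O)-c$, and does not depend on $n$.
Let $n\to\infty$, then $\epsilon\to0$, and finally $s\to\pm0$. This proves \eqref{goal}.

A translation invariant Gibbs measure exists by compactness, so there is exactly one periodic
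Gibbs measure. If the rectangles carrying $O$ and $O'$ are separated by $m$ rows, then
$\nu(OO')=\langle\Upsilon,X[O]\mathbf T^mU^jX[O']\Upsilon\rangle$ for some $j$. By Lemma~\ref{L6}
their covariance is $O(\max|\tau|^m)$, uniformly in $j$. Reflection in a diagonal preserves
\eqref{cell}, and hence $\nu$. This gives the same bound for horizontal separation.

\subsection{Evaluation of the traces}

By \eqref{XO} and \eqref{goal}, the density of the spins of $Q$ is $\Xi^{-1}\prod\mathsf c$ times
\[
\Tr_\K\big((A_\by\rho^D)^*\,M_{x'_1}\cdots M_{x'_h}\,A_{\by'}\rho^D\,M_{x_h}\cdots M_{x_1}\big).
\]
Let $\widehat M$ denote a product of operators $M_x(\eta/2)$. By \eqref{AM},
$A_\by\rho^D=\rho^{D/2}\widehat M_\by\rho^{D/2}$. Similarly,
$\rho^{D/2}M_{x_1}\cdots M_{x_h}\rho^{D/2}=e^{-(\eta-\alpha)D}\widehat M_\bx e^{-\alpha D}$.
The trace thus equals
\[
\Tr_\K\big(\widehat M_{\rm bottom}\,e^{-(\eta-\alpha)D}\,\widehat M_{\rm left}\,e^{-\alpha D}\,
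\widehat M_{\rm top}\,e^{-(\eta-\alpha)D}\,\widehat M_{\rm right}\,e^{-\alpha D}\big),
\]
with all sides read clockwise. Move the first factor $\Phi^x(\eta/2)$ to the end. The product
then consists of the factors
\[
\Phi_x(\eta/2)\,e^{-\gamma D}\,\Phi^y(\eta/2)=n(x)\,n(y)\,N_{-\gamma}(x,y)\;e^{-\gamma L}\,V_\gamma(x,y)\,e^{-\gamma L},
\]
where we used \eqref{PhiV}. This is \eqref{main}, and the Theorem is proved.

For the two marginals take $Q$ to be one cell. If $O$ depends only on the right spin $x$, then
$X[O]Y=\int_xO(x)M_xYM_x$. By \eqref{contr} the density of $x$ is
$\Xi^{-1}\Tr\rho^{2d}=1/|\mu|$, which is \eqref{one}. If $O$ also depends on the bottom spin $y$,
then \eqref{contr}, \eqref{AM} and \eqref{R1} give the density
\[
\Xi^{-1}\Tr\big(B_y\rho^dB_y^*\,A_y\Phi^x(\alpha)\rho^d\Phi_x(\alpha)\big)
=\Xi^{-1}\,\W_\alpha(x,y)\,\Tr\big(\rho^d\,\Phi_y(\alpha)\Phi^x(0)\,\rho^d\,\Phi_x(\alpha)\Phi^y(0)\big).
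\]
By \eqref{PhiV} this is \eqref{two}. The first terms of its expansion follow from
$\langle0|T^x_1V_\alpha(x,y)\vac=2\cos y-2\cos x\cosh\alpha/\cosh\eta$ and
$\|T^x_{-1}\vac\|^2=4\beta_1(\cosh^2\eta-\cos^2x)$.

\section{Conclusion}

Formula \eqref{main} gives every local correlation function of the master model on the
homogeneous square lattice. At no physical value of the two temperatures do two periodic phases
coexist. The spins label representations of the deformed Virasoro algebra, the single-spin
weight is the measure in a direct integral decomposition, and the edge weight is an exchange
coefficient of vertex operators. Lemma~\ref{L5}(a) also determines the spectrum of the corner
transfer matrix: the eigenvalue $j$ of $D$ occurs as many times as there are partitions of $j$
into odd parts.

We have not excluded non-periodic Gibbs measures, and we have not treated inhomogeneous
rapidities. The root-of-unity limits of \cite{BS} lie outside the regimes \eqref{reg}, where the
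positivity used here is lost. Whether \eqref{main} can be followed into those limits remains open.

\appendix
\section{Proof of Lemma \ref{L4}}

Introduce the coherent states
\[
c(t,u)=\exp\Big(\sum_{n\ge1}\frac{\xi_nb_{-n}}n\Big)\vac,\qquad
\xi_n=\frac{(-t)^n}{m_n}-\frac{(-u)^n}{1-q_2^n},\qquad c(t)=c(t,0).
\]
Then $c(t,t)=c(q_1t)$, and $C_\omega\vac$ is a constant multiple of $c(\rho\omega^2)$. We compute
$I(t',t;s)=\langle c(\bar t'),s^Dc(t)\rangle$. It is analytic in $|t|,|t'|,|s|<1$ and continuous
up to $|s|=1$. So we may take $t,t',u$ small and non-zero, and $|s|=1$.

Put $w=-\rho z$, $\Gamma(w)=\exp\sum(-w)^nb_{-n}/n$ and $Y(z)=\exp\big(-\sum\beta_n\xi_n(\rho/z)^n/n\big)$.
Applying \eqref{tw} to the coherent state gives, in an annulus $\epsilon<|z|<\rho$,
\begin{equation}\label{A1}
(z/\rho)^{1/2}\,Y(z)\,\TT(z)\,c(t,u)=
\Big[\Gamma(w/\rho^2)^{-1}-\frac{(w-t)(w-q_1u)}{\rho\,(w-u)}\,\Gamma(w)\Big]c(t,u).
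\end{equation}
For $u=0$ we have $Y=g(t/z)$, and the right side is $(1+t/\rho)c(t)+O(z)$. Take the adjoint
of this case. For $\ell=\langle c(\bar t')|s^D$, with $s'=st'/\rho$ and $B=\rho ss'$, it gives
\begin{equation}\label{A2}
(\rho z)^{-1/2}\,g(Bz)\,\ell\,\TT(z)=(s+s')\,\ell+O(1/z).
\end{equation}

Let $\varphi(u)=\ell\,c(t,u)$, and apply $(w-u)g(Bz)\ell$ to \eqref{A1}. The right side is regular
for $|z|<\rho$, and \eqref{A2} controls the left side for $|z|>\epsilon$. The result is therefore
a polynomial in $w$ of degree at most two, whose coefficient of $w^2$ is $-(s+s')\varphi(u)/\rho$.
We have $\Gamma(u)c(t,u)=c(t,q_2u)$ and $\Gamma(u/q_2)^{-1}c(t,u)=c(t,u/q_2)$. With
$v=q_1/\rho=\rho/q_2$, the values of the polynomial at $w=0,\ u,\ q_1u$ are thus
\[
-u(1+vt)\varphi(u),\qquad
\frac{u(1-q_1)(t-u)}\rho\,g(-Bu/\rho)\,\varphi(q_2u),\qquad
-u(1-q_1)\,g(-vBu)\,\varphi(u/q_2).
\]
Equating their second divided difference to the coefficient of $w^2$, we get
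\[
g(-vBu)\,\varphi(u/q_2)-\big(1+vt-v(s+s')u\big)\varphi(u)+v(t-u)\,g(-Bu/\rho)\,\varphi(q_2u)=0 .
\]
Substitute
\[
\varphi(u)=\frac{(Bu;q_2)_\infty}{\prod_{j\ge0}g(-\rho Bq_2^ju)}\,y(u)
=\frac{K(\rho^2Bq_1u)}{K(\rho^2Bu)}\,(Bu;q_2)_\infty\,y(u).
\]
The equation becomes
\[
(1-Bu/q_2)\,y(u/q_2)-\big(1+vt-v(s+s')u\big)y(u)+v(t-u)\,y(q_2u)=0 .
\]
Comparing Taylor coefficients, and then using the $q$-Gauss sum \cite[(1.5.1)]{GR} at $u=t$, we find
\[
\frac{y(u)}{y(0)}=\sum_{n\ge0}\frac{(1/s;q_2)_n(1/s';q_2)_n}{(q_2;q_2)_n(\rho t;q_2)_n}(Bu)^n,\qquad
\frac{y(t)}{y(0)}=\frac{(\rho st;q_2)_\infty(stt';q_2)_\infty}{(\rho t;q_2)_\infty(Bt;q_2)_\infty}.
\]
Now $\varphi(0)=I(t',t;s)$ and $\varphi(t)=I(t',q_1t;s)$. Iterating $t\mapsto q_1t$ gives
\[
I(t',t;s)=I(t',0;s)\,\frac{\{\rho t\}\,K(\rho^2s^2tt')}{\{\rho st\}\{stt'\}},\qquad
I(t',0;s)=I(0,0;s)\,\frac{\{\rho t'\}}{\{\rho st'\}},
\]
where the second formula is the complex conjugate of a special case of the first.

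At $s=0$ this shows that $\langle\Omega,c(t)\rangle=\langle\Omega\vac\{\rho t\}$, which does not
vanish. Hence the phase $\theta(x)$ can be chosen continuously so that $\langle\Omega,B_x\vac>0$.

By \eqref{G}, $s^Dc(\rho/s)$ is proportional to $c(\rho s)$ for $|s|=1$. Pairing with $\Omega$
shows that the factor is $\{\rho^2/s\}/\{\rho^2s\}$. Pairing with $\vac$ then gives
$I(0,0;s)=\{\rho^2\}/\{\rho^2s\}$. Altogether,
\[
I(t',t;s)=\frac{\{\rho^2\}\,\{\rho t\}\,\{\rho t'\}\;K(\rho^2s^2tt')}
{\{\rho^2s\}\,\{\rho st\}\,\{\rho st'\}\,\{stt'\}} .
\]
Put $t'=\rho e^{-2ix}$ and $t=\rho e^{2iy}$, and replace $s$ by $se^{i(x-y)}$. The factors
depending on $s$ become $N_\gamma(x,y)$ with $e^\gamma=\rho s$. This proves \eqref{Mehler} with
$n(x)=\langle\Omega,B_x\vac$. The case $x=y$, $s=1$ gives $n(x)^2N_{-\eta}(x,x)=1$. \qed

\end{document}
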